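\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\begin{document}
\title[Restriction and resolvent estimates in four dimensions]
{Restriction and resolvent estimates for arbitrary smooth hypersurfaces in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Knapp's example is the only obstruction to $L^2$ Fourier restriction on a smooth hypersurface in $\R^4$, except possibly at the endpoint. No convexity, analyticity or finite type condition is assumed. We also obtain the non-endpoint affine Stein--Tomas theorem in $\R^4$, uniform resolvent estimates for homogeneous elliptic multipliers on $\R^4$, and Strichartz estimates for all real polynomial symbols on $\R^3$. The proofs use a class of semialgebraic oscillating functions on $\R^3$ which is stable under the Fourier transform.
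\end{abstract}
\maketitle

\section{Introduction}

We study how the geometry of a characteristic hypersurface governs Lebesgue space bounds for resolvents and propagators with constant coefficients. In four dimensions we give an answer which is sharp apart from endpoints.

We write $\hat f$ for the unitary Fourier transform, $m(D)$ for the multiplier with symbol $m$, and $\|T\|_{q'\to q}$ for the norm of $T:L^{q'}\to L^q$. Throughout,
\[
2<q<\infty,\qquad \frac1q+\frac1{q'}=1,\qquad \theta=1-\frac2q,\qquad \langle t\rangle=\sqrt{1+t^2}.
\]
A \emph{box} is a non-degenerate parallelepiped of any position and shape. The Hessian matrix of $P$ is $P''$, and $L$ always denotes a real affine function.

Let $a(\xi)$ be smooth and positive on $\R^n\setminus\{0\}$ and homogeneous of degree one. Put $p=a^m$ with $m>1$, and $\Sigma=\{a=1\}$. Chihara \cite{chihara} bounded $|D|^{m-1}(\zeta-p(D))^{-1}$, uniformly in $\zeta$, between $L^2$ spaces with power weights, by means of trace estimates on $\Sigma$. He asked what part the curvature of $\Sigma$ plays in such bounds, and showed that for these weights it plays none.

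In Lebesgue spaces curvature is decisive. The trace estimate becomes the restriction estimate
\begin{equation}\label{restr}
\|\hat f\|_{L^2(\mu)}\leqslant C\|f\|_{L^{q'}(\R^n)}
\end{equation}
for a measure $\mu$ on a hypersurface. Knapp's example, in which $\hat f$ is a bump function adapted to a box, shows that \eqref{restr} requires
\begin{equation}\label{knapp}
\mu(\Theta)\leqslant C|\Theta|^\alpha\quad\text{for all boxes }\Theta,
\end{equation}
with $\alpha=2/q$. This condition was studied by Oberlin \cite{oberlin} and Gressman \cite{gressman}. The basic question is whether it is also sufficient.

For non-vanishing curvature it is, by the Stein--Tomas theorem \cite{tomas}, and the corresponding resolvent estimate for the Laplacian is due to Kenig, Ruiz and Sogge \cite{krs}. For convex hypersurfaces of finite type see \cite{bnw}, \cite{iosevich}. Without convexity the decay rate of $\hat\mu$ no longer determines the range of \eqref{restr}. Ikromov and M\"uller \cite{im} found the exact range, endpoint included, for a class of finite type surfaces in $\R^3$ containing the analytic ones. Their necessary conditions come from Knapp examples.

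A related problem is to recover the Stein--Tomas range on every hypersurface by using the affine measure $|\mathcal K|^{1/(n+1)}d\sigma$. Here $\mathcal K$ is the Gaussian curvature and $d\sigma$ is the surface measure. Kenig, Ponce and Vega \cite{kpv} introduced the corresponding estimates for dispersive equations. In $\R^3$, Carbery, Kenig and Ziesler \cite{ckz} treated graphs of homogeneous polynomials, and Li \cite{li} treated all smooth surfaces up to $\e$-losses. We know of no solution of either problem for general hypersurfaces in $\R^4$.

The purpose of this paper is to solve both problems in $\R^4$, up to the endpoint. A \emph{weight} is a function $w=\chi|W|^\gamma$, where $\chi\geqslant0$ is smooth and compactly supported, $W$ is smooth, and $\gamma\geqslant0$. Our results are as follows.

\begin{theorem}\label{thm:restriction}
Let $S\subset\R^4$ be any smooth hypersurface, and let $d\mu=w\,d\sigma$ for a weight $w$ on $S$.
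\begin{description}
\item[I] If \eqref{knapp} holds for some $\alpha\in(0,1)$, then \eqref{restr} holds for all $q>2/\alpha$.
\item[II] If $w=\chi|\mathcal K|^{1/5}$, then \eqref{restr} holds for all $q>10/3$.
\end{description}
\end{theorem}

Part I with $\gamma=0$ determines the critical exponent for the surface measure on every compact smooth hypersurface in $\R^4$. In Part II the number $10/3$ is optimal unless $\mu=0$.

\begin{theorem}\label{thm:resolvent}
Let $n=4$. Let $S=\Sigma$, $w$ and $q$ be as in either part of Theorem~\ref{thm:restriction}, and extend $w$ to be homogeneous of degree zero. Then
\begin{equation}\label{resolvent}
\sup_{\zeta\in\C\setminus[0,\infty)}
\bigl\|\,|D|^{m-4\theta}w(D)(\zeta-p(D))^{-1}\bigr\|_{q'\to q}<\infty.
\end{equation}
Conversely, for any weight $w$ and any $q$, \eqref{resolvent} implies \eqref{knapp} with $\alpha=2/q$.
\end{theorem}

Both theorems come from decay estimates in three space dimensions.

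\begin{theorem}\label{thm:decay}
Let $P\in C^\infty(\R^3)$ be real, let $w$ be a weight on $\R^3$, and let $\e>0$.
\begin{description}
\item[I] For all $t\in\R$,
\[
\|e^{itP(D)}w(D)\|_{q'\to q}\leqslant C\langle t\rangle^\e M(t),
\qquad
M(t)=\sup_{\Theta,L}|\Theta|^{\theta-1}\int_{\Theta\cap\{|tP-L|\leqslant1\}}w\,d\xi.
\]
\item[II] If $w=\chi|\det P''|^\beta$ and $0<2\beta\leqslant\theta\leqslant1/2$, then
\begin{equation}\label{damped}
\|e^{itP(D)}w(D)\|_{q'\to q}\leqslant C\langle t\rangle^{-3\beta+\e}.
\end{equation}
\end{description}
\end{theorem}

The bound $\beta\leqslant1/4$ cannot be relaxed. Take $P=(|\xi|^2-1)^2$ and a radial $\chi$ which equals one on the unit sphere and is supported near it. Then $\int e^{itP}w\,d\xi\sim ct^{-1/2-\beta}$ with $c\ne0$, so \eqref{damped} fails for every $q$ when $\beta>1/4$.

The same proof gives a statement without frequency cutoff.

\begin{corollary}\label{cor:strichartz}
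Let $P$ be any real polynomial on $\R^3$. If $2<q\leqslant4$, $2/r+3/q=3/2$ and $\e>0$, then
\[
\bigl\|\,|\det P''(D)|^{\theta/4}e^{itP(D)}\phi\bigr\|_{L^r([0,1];L^q(\R^3))}
\leqslant C\|\phi\|_{H^\e(\R^3)}.
\]
\end{corollary}

We do not prove endpoint estimates, and we do not treat $n\geqslant5$.

The main case of Theorem~\ref{thm:decay} is $q=4$. As in Tomas's argument, we split the multiplier into a bounded function and a function with bounded Fourier transform. Caustics prevent us from doing this in one step. We therefore cut off the large values alternately in $\xi$ and in $x$. Each cut reduces the $L^2$ norm by a power, and the essential point is that in three variables the Knapp condition survives the Fourier transform.

Some ingredients have precedents. Decomposing an oscillatory integral by level sets of its phase is the idea of the stationary set method \cite{bgzz}. Classes of oscillating subanalytic functions stable under integration were constructed in \cite{ccmrs}. Flat boxes are basic in decoupling \cite{liyang}, and our extremal choice of a box is akin to the normalization in \cite{gressman}.

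We now deduce Theorem~\ref{thm:restriction} from Theorem~\ref{thm:decay}. By a partition of unity we may assume that $S$ is the graph of $P$, and that $\mu$ is the lift of $w\,d\xi$ for a weight $w$ on $\R^3$. Estimate \eqref{restr} is equivalent to the boundedness of
\[
f\longmapsto\int_\R e^{i(t-s)P(D)}w(D)f(s)\,ds
\]
from $L^{q'}(\R^4)$ to $L^q(\R^4)$. By Young's inequality it suffices to show
\begin{equation}\label{young}
\|e^{itP(D)}w(D)\|_{q'\to q}\leqslant C\langle t\rangle^{-\kappa}\quad\text{for some }\kappa>2/q.
\end{equation}
In Part I, the graph over $\Theta\cap\{|tP-L|\leqslant1\}$ lies in a box of volume $2|\Theta|/|t|$. When $|\Theta|\geqslant1$ we replace $\Theta$ by a fixed cube containing the support of $w$. Thus the integral in $M(t)$ is at most $C|t|^{-\alpha}\min(|\Theta|,1)^\alpha$. Since $1-\theta=2/q<\alpha$, we get $M(t)\leqslant C\langle t\rangle^{-\alpha}$, and \eqref{young} follows. In Part II, \eqref{damped} with $\beta=1/5$ gives \eqref{young} for $10/3<q\leqslant4$. Larger $q$ follow by interpolating \eqref{restr} with the trivial $L^1$ bound.

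Section~2 collects facts on semialgebraic functions. Section~3 contains the geometry of flat boxes, and Section~4 the analysis of Fourier transforms. Theorem~\ref{thm:decay} and Corollary~\ref{cor:strichartz} are proved in Section~5, and Theorem~\ref{thm:resolvent} in Section~6.

\section{Semialgebraic functions}

In Sections 2--5, $R$ is a large parameter. A set or function depending on $R$ is \emph{definable} if it, or its graph, is a Boolean combination of boundedly many polynomial inequalities of bounded degree. The bounds are independent of $R$ and uniform over any family under discussion. The coefficients are unrestricted.

By the Tarski--Seidenberg theorem, objects obtained from definable ones by a fixed first order formula are definable. This includes derivatives, which we set equal to zero on the null set where they do not exist. On any line a real definable function is monotone on each of boundedly many pieces. We also use cylindrical decomposition in the following form (see \cite{bpr}, \cite{basu}).

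\begin{description}
\item[(CD)] Given $N$ definable subsets of $\R^k$, one can partition $\R^k$ into $O(N^{c(k)})$ definable sets, each contained in or disjoint from each given set. The exponent depends only on $k$.
\end{description}

The numbers $A$ (large) and $\e,\eta$ (small) are arbitrary but fixed. The constants $C$, the implied constants, and the bounds in the word ``definable'' may depend on them and on the corresponding bounds for the data. \emph{The letter $C_0$ is reserved for absolute constants}, which may change from line to line. A number is \emph{moderate} if it lies between $R^{-C}$ and $R^C$. An error is \emph{negligible} if it can be made smaller than any prescribed negative power of $R$.

Call a real function $f$ \emph{regular} on a complex ball $B$ with real centre if it extends holomorphically from the real points of $B$ and satisfies $\sup_B|f|\leqslant C\inf_B|f|$. Cauchy's inequalities then control its derivatives on smaller balls. A complex valued function is regular if its real and imaginary parts are.

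\begin{lemma}\label{lem:regular}
Let $f$ be definable on $\R^k$.
\begin{enumerate}
\item[(i)] Let $0<\sigma<1$. Outside a definable set of measure $O(\sigma)$, each point of $[-1,1]^k$ is the centre of a ball of radius $\sigma$ on which $f$ is regular.
\item[(ii)] Write the variables as $(s,y)\in\R\times\R^{k-1}$. There are boundedly many definable functions of $y$, called \emph{breakpoints}, with the following property. For almost every $y$, the function $f(\cdot,y)$ is regular on each disc with real centre whose radius is at most half the distance from its centre to the breakpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $f$ real. Its graph lies in the zero set of a square-free polynomial $F(u,v)=\sum c_i(u)v^i$ of bounded degree. Let $\Delta(u)$ be the product of the non-zero $c_i$, the discriminant of $F$ in $v$, and a non-zero polynomial of bounded degree vanishing at the discontinuities of $f$.

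Let $B$ be a ball with real centre, in $\C^k$ or in a complex coordinate line, and suppose that $\Delta$ has no zero on its double. The roots of $F$ are holomorphic and distinct on $B$, and $f$ agrees with one of them. Factoring $c_i$ on complex lines shows that $|c_i|$ varies by a bounded factor on $B$. A root $v$ which is not identically zero does not vanish on $B$, and at each point two of the non-zero terms $c_iv^i$ have comparable moduli. Hence $\log|v|$ stays within a bounded distance of a set with boundedly many elements. Since $B$ is connected, $f$ is regular on $B$.

For (ii), take the real parts of the roots of $\Delta(\cdot,y)$. For (i), suppose that $\Delta$ has a complex zero within $2\sigma$ of $u$. By Taylor's formula, apart from a null set of $u$, we have $|\p_iG(u)|\gtrsim|G(u)|/\sigma$ for some $i$ and some non-zero derivative $G$ of $\Delta$, possibly $\Delta$ itself. On almost every line parallel to the $i$th axis, this places $u_i$ within $O(\sigma)$ of a root of $G$.
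\end{proof}

Suppose that $N\leqslant R$ definable functions of $(s,y)$ are given on $[-R^C,R^C]^k$. Collect their breakpoints together with $\pm R^C$, and use (CD) to fix the order of these points. Cut each gap by the affine image of a fixed Whitney decomposition of $(0,1)$, and drop the very short intervals. Up to a set of measure $R^{-A}$, the cube is then the disjoint union of $O(N^{C_0}\log R)$ definable sets $\{s\in I(y)\}$, which we call \emph{strips}. The length $|I(y)|$ is moderate, and all $N$ functions are regular on the disc of radius $|I(y)|$ concentric with $I(y)$.

\begin{lemma}\label{lem:integral}
Let $K=\lceil R^\eta\rceil$, $k\leqslant4$ and $N\leqslant K^{C_0}$. Let $f_1,\dots,f_N$ be definable on $\R^k\times\R^3$, bounded by $R^C$ and supported in a cube of side $R^C$. Up to a set of measure $R^{-A}$, the projection of the cube to $\R^k$ is the disjoint union of $O(K^{C_0})$ definable sets, on each of which
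\[
\sum_i\int_{\R^3}f_i(x,\xi)\,d\xi
\]
differs almost everywhere by at most $R^{-A}$ from a definable function.
\end{lemma}

\begin{proof}
Cut each interval of a strip into $K$ equal parts. On each part, a regular function bounded by $R^C$ differs from its Taylor polynomial of degree $l$ by $O(R^CK^{-l})$, which is negligible. Integrating these polynomials in $\xi_3$, $\xi_2$ and $\xi_1$ in turn, we reduce to a sum of $O(K^{C_0})$ definable functions of $x$, each bounded by $R^C$.

We treat such sums, with values in any fixed finite dimensional space, by induction on $k$. The case $k=0$ is trivial. Write $x=(s,y)$, take strips common to all the summands, and cut them into $K$ parts. On each part the sum differs negligibly from $\sum_{j\leqslant l}c_j(y)t^j$, where $t\in[0,1]$ is the normalized coordinate of the interval. The vector $(c_j)_j$ is a sum of $O(K^{C_0})$ definable functions of $y$ bounded by $R^C$, so the induction hypothesis applies to it. The degree $l$ affects the implied constants but not the exponent of $K$.
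\end{proof}

\begin{lemma}\label{lem:chart}
Up to a set of measure $R^{-A}$, a definable set $\Omega\subset[-R^C,R^C]^3$ is the disjoint union of $O(\log^3R)$ sets $\Xi(G)$. Here $G\subset[0,1]^3$ is definable, $|G|\geqslant1/8$, and
\[
\Xi(u)=\bigl(\phi_1+\ell_1u_1,\ \phi_2(u_1)+\ell_2u_2,\ \phi_3(u_1,u_2)+\ell_3u_3\bigr),
\]
with moderate constants $\ell_i$ and definable $\phi_i$ bounded by $R^C$. If $\Omega\subset[0,1]^3$, then $\ell_i\leqslant1$ and $|\phi_i|\leqslant1$.
\end{lemma}

\begin{proof}
The fibres of $\Omega$ in the third variable consist of boundedly many intervals. Separate them according to their order and to the dyadic number $\ell_3$ for which the length lies in $(\ell_3/2,\ell_3]$, dropping very short ones. Let $\phi_3$ be the left endpoint, extended by zero. Then repeat the procedure on the base of each piece.
\end{proof}

\section{Flat boxes}

A \emph{wave} is a function $h=be^{iP}$, where $b$ is complex and definable, $P$ is real and definable, $|b|+|P|\leqslant R^C$, and $\Omega=\{b\ne0\}$ lies in the ball of radius $R^C$. A box is \emph{flat} for $h$ if it is contained in $\Omega\cap\{|P-L|\leqslant1\}$ for some $L$. For moderate $B$ and $\delta$, we say that $h$ has \emph{type} $(B,\delta)$ if $|b|\leqslant B$ and every flat box has volume at most $\delta$.

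The first two lemmas are the only places where it matters that there are three variables.

\begin{lemma}\label{lem:inner}
Let $Z$ be a definable subset of positive measure of a box $\Theta\subset\R^3$. Then $Z$ contains a box of volume
\[
\gtrsim\frac{|Z|^2}{|\Theta|}\Bigl(\log\frac{2|\Theta|}{|Z|}\Bigr)^{-6}.
\]
\end{lemma}

\begin{proof}
We may take $\Theta=[0,1]^3$. Lemma~\ref{lem:chart} holds for all $R\geqslant2$. With $R=2/|Z|$ and $A=1$ it gives $\Xi(G)\subset Z$ with $\ell_1\ell_2\ell_3\gtrsim|Z|/\log^3R$.

Apply Lemma~\ref{lem:regular}(i) to $1_G,\phi_2,\phi_3$, with $\sigma$ a small constant. We find in $G$ a ball of radius $\gtrsim1$, with centre $u^0$, on which the $\phi_i$ have bounded first and second derivatives. Let $\Xi_0$ be the first order Taylor polynomial of $\Xi$ at $u^0$, and suppose that
\[
|v_1|\leqslant c(\ell_2\ell_3)^{1/2},\qquad |v_2|\leqslant c\ell_3^{1/2},\qquad |v_3|\leqslant c.
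\]
Solving $\Xi(u^0+v')=\Xi_0(u^0+v)$ one coordinate at a time, we get
\[
v_1'=v_1,\qquad v_2'=v_2+O(c^2\ell_3),\qquad v_3'=v_3+O(c^2).
\]
For small $c$ the points $\Xi_0(u^0+v)$ therefore lie in $Z$. They form a box of volume $\gtrsim\ell_1\ell_2^{3/2}\ell_3^2\geqslant(\ell_1\ell_2\ell_3)^2$.
\end{proof}

We need the classification of de Bondt and van den Essen \cite{bve}. If $f$ is a complex polynomial in three variables with $\det f''\equiv0$, then in suitable linear coordinates either
\begin{equation}\label{hesse}
\p_3f\ \text{is constant},\qquad\text{or}\qquad f=f_1(\xi_1)+f_2(\xi_1)\xi_2+f_3(\xi_1)\xi_3.
\end{equation}
For real $f$ the coordinates can be taken real. In the first case, use the real or imaginary part of the direction. In the second case $f''$ vanishes on a fixed plane $\Pi$. If $\Pi$ is not real, the real line $\Pi\cap\overline\Pi$ lies in the kernel of $f''$, and we are in the first case.

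For $z\in\R^{10}$ let $\psi_z$ be the polynomial of degree at most two on $\R^3$ with coefficient vector $z$.

\begin{lemma}\label{lem:poly}
Let $u:\R^3\to\R^3$ and $P:\R^3\to\R$ be polynomials of degree at most $N$, with $u(0)=0$ and $u'(0)$ invertible. There are a box $\Theta$ and an affine function $L$ such that $|u|\leqslant1$ and $|P-L|\leqslant1/2$ on $\Theta$, and
\[
\max_{\xi\in\Theta,\ |z|\leqslant1}\bigl|\det(P+\psi_z(u))''(\xi)\bigr|\geqslant c_N|\Theta|^{-2}.
\]
\end{lemma}

\begin{proof}
Subtracting an affine function, assume $P(0)=0$ and $\nabla P(0)=0$. The matrices $T$ with $|u\circ T|\leqslant1$ and $|P\circ T|\leqslant1/2$ on $[-1,1]^3$ form a compact neighbourhood of zero. Choose one with $|\det T|$ maximal. After a linear change of variables it is the identity, and we take $\Theta=[-1,1]^3$.

If the lemma is false, a sequence of pairs normalized in this way converges to a pair $(\bar u,\bar P)$ with $\det(\bar P+\psi_z(\bar u))''\equiv0$ for all $z$. At any given point, a smooth function of $\bar u$ has the same Hessian as some $\psi_z(\bar u)$. Hence $f=\bar P+|\bar u|^{2N}$ satisfies $\det f''\equiv0$, and \eqref{hesse} applies.

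If $f$ is affine on a line, then $\bar u$ is constant there, since otherwise $|\bar u|^{2N}$ would have degree at least $2N$ on that line. So in the first case of \eqref{hesse}, $\bar u$ and $\bar P$ are independent of $\xi_3$. In the second case, $\bar u$ depends only on $\xi_1$ and $\bar P$ is affine in $(\xi_2,\xi_3)$. In these coordinates put, respectively,
\[
T_s=\operatorname{diag}(s,s,s^{-3})\qquad\text{or}\qquad T_s=\operatorname{diag}(s^3,s^{-2},s^{-2}).
\]
Then $\det T_s=1/s$, while $\bar u\circ T_s\to0$ and $\bar P\circ T_s\to0$ as $s\to0$. For a fixed small $s$ this contradicts maximality for the late members of the sequence.
\end{proof}

The next lemma converts the absence of large flat boxes into a lower bound for a Hessian. The phase may have to be changed by a bounded function.

\begin{lemma}\label{lem:hessian}
Let $h=be^{iP}$ have type $(B,\delta)$ on $\R^3$, and let $\tau=R^{-\e}$. Apart from a set of measure $O(\tau|\Omega|)+R^{-A}$, the set $\Omega$ is the disjoint union of $O(\log^3R)$ definable sets, on each of which
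\[
|\det(P+\psi)''|\gtrsim\tau^{12}\delta^{-2}
\]
for some definable $\psi$ with $|\psi|\lesssim1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:chart} it suffices to treat one set $\Xi(G)$. The map $\Xi$ is a bijection of $\R^3$ with constant Jacobian. Let
\[
j(u,z)=\det(P+\psi_z\circ\Xi^{-1})''(\Xi(u)).
\]
This is a polynomial of degree at most three in $z$, with coefficients definable in $u$. Let $V(u)$ be the sum of their moduli. By Lemma~\ref{lem:regular}(i), for $u^0\in G$ outside a set of measure $O(\tau)$, these coefficients and the functions $1_G$, $\phi_i$, $P\circ\Xi$ are regular on the ball of radius $\tau$ about $u^0$. We claim that $V(u^0)\gtrsim\tau^{12}\delta^{-2}$ for such $u^0$.

Let $\tilde\Xi$ and $\tilde Q$ be Taylor polynomials of $\Xi$ and $P\circ\Xi$ at $u^0$, of large fixed degree. On $|u-u^0|\leqslant2\tau^2$ the errors are negligible in $C^2$. Since $\tilde\Xi$ is triangular, its inverse $\tilde u$ is a polynomial of bounded degree. Apply Lemma~\ref{lem:poly}, with origin $\Xi(u^0)$, to $\tau^{-2}(\tilde u-u^0)$ and $\tilde Q\circ\tilde u$. Let $\Theta$ be the resulting box.

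Near $u^0$ the first two derivatives of $\Xi$ and $P\circ\Xi$, and the numbers $1/\ell_i$, are bounded by $R^C$, with $C$ independent of the Taylor degree. Hence each $\xi\in\Theta$ equals $\Xi(u)$ for a point $u$ negligibly close to $\tilde u(\xi)$. It follows that $\Theta$ is flat for $h$, so $|\Theta|\leqslant\delta$. For the same reason the determinant in Lemma~\ref{lem:poly} differs negligibly from a value $j(u,z)$ with $|u-u^0|\leqslant\tau^2$ and $|z|\lesssim\tau^{-4}$. Therefore $\delta^{-2}\lesssim\tau^{-12}V(u^0)$, as claimed.

There is a fixed finite set of vectors $z$ on which $\max_z|j(u,z)|\gtrsim V(u)$. Partition $G$ according to the maximizing $z$, and take $\psi=\psi_z\circ\Xi^{-1}$ on $\Xi(G)$ and $\psi=0$ elsewhere.
\end{proof}

\section{Fourier transforms of waves}

We first show that the stationary phase bound holds away from a part of small $L^2$ norm. Write $s_+=\max(s,0)$.

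\begin{lemma}\label{lem:generic}
Let $0\leqslant k\leqslant3$ and $\tau=R^{-\e}$, and let $h=be^{iP}$ be a wave on $\R^k$. Suppose that $|b|^2\leqslant|\det(P+\psi)''|$ almost everywhere, for a definable $\psi$ with $|\psi|\leqslant1/\tau$. Then
\[
\bigl\|(|\hat h|-\tau^{-C_0})_+\bigr\|_2\leqslant\tau\|b\|_2+R^{-A}.
\]
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ the determinant is $1$ and there is nothing to prove. Write the variables as $(s,y)$, and take strips for $b$, $P$, $P_{ss}$ and $\psi$. There are $O(\log R)$ of them. It therefore suffices to obtain the bound $O(\tau^{3/2}\|b\|_2)$, up to a negligible error, when $b$ is real and supported in one strip $\{s\in I(y)\}$. Splitting the set of $y$ and taking complex conjugates, we may assume $P_{ss}\geqslant0$ there.

Let $t\in[-1/2,1/2]$ be the normalized coordinate of $I=I(y)$, and let $\bar b(y)$ be the value of $|b|$ at $t=0$. On $I$ we have $|b|\approx\bar b$, the variation of $b$ is $O(\bar b)$, and $|\psi_t|+|\psi_{tt}|\lesssim1/\tau$. Put
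\[
K=\tau^{-3},\qquad \Phi=P+\psi+\kappa t^2\quad(K\leqslant\kappa\leqslant2K),\qquad \gamma(y)=K+P_{tt}\big|_{t=0}.
\]
Then $\Phi_{tt}\approx\gamma$ on $I$.

At almost every point, $\det\Phi''$ is a polynomial of degree at most three in $\kappa$, of modulus at least $|b|^2$ at $\kappa=0$. Thus it has modulus at least $K^{-9}|b|^2$ for all but a fraction $O(K^{-3})$ of $\kappa\in[K,2K]$. By Fubini's theorem we can fix $\kappa$ so that the set $Z=\{|\det\Phi''|<K^{-9}|b|^2\}$ satisfies
\begin{equation}\label{badset}
\int_Z|b|^2\lesssim K^{-3}\|b\|_2^2.
\end{equation}

Consider the partial transform
\[
H(\rho,y)=\int_Ib\,e^{i(P-\rho s)}\,ds.
\]
The interval $\Phi_s(I)$ contains the $cK/|I|$-neighbourhood of $P_s(I)$. For $\rho\notin\Phi_s(I)$, the first derivative test gives $|H|\lesssim\bar b/\operatorname{dist}(\rho,P_s(I))$. This part of $H$ has $L^2$ norm $O(K^{-1/2}\|b\|_2)$.

For $\rho\in\Phi_s(I)$, define $s_\rho\in I$ by $\Phi_s(s_\rho,y)=\rho$, let $t_\rho$ be its normalized coordinate, and put
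\[
\Phi^*(\rho,y)=\Phi(s_\rho,y)-\rho s_\rho,\qquad \omega(y)=\bar b\,|I|\gamma^{-1/2}.
\]
The change of variables $\rho=\Phi_s$ gives
\begin{equation}\label{change}
\omega^2\,d\rho\approx|b|^2\,ds,\qquad \det\Phi^*_{yy}=\frac{\det\Phi''}{\Phi_{ss}}.
\end{equation}
When $|t-t_\rho|\geqslant K\gamma^{-1/2}$, we have
\[
|\p_t(P-\rho s)|\geqslant c\gamma|t-t_\rho|-CK\gtrsim K\gamma^{1/2}.
\]
These values of $t$ contribute $O(\omega/K)$ to $H$, which has $L^2$ norm $O(K^{-1}\|b\|_2)$. In the rest of the integral put $t=t_\rho+r\gamma^{-1/2}$. It becomes
\begin{equation}\label{super}
\int_{-K}^Kb_r(\rho,y)\,e^{i(\Phi^*+\psi_r)(\rho,y)}\,dr,
\qquad |b_r|\lesssim\omega,\quad|\psi_r|\lesssim K^2,
\end{equation}
with definable $b_r$ and $\psi_r$.

By \eqref{badset} and \eqref{change}, the part of \eqref{super} where $(s_\rho,y)\in Z$ has $L^2$ norm $O(K^{-1/2}\|b\|_2)$. Elsewhere $|b_r|^2\lesssim K^9|\det\Phi^*_{yy}|$. For fixed $r$ and $\rho$, apply the induction hypothesis in $y$ to this part of the integrand, divided by $CK^{9/2}$. We use $-\psi_r$ in place of $\psi$, and $K^{-3}$ in place of $\tau$. Integrating in $\rho$ and $r$, we find that the transform in $y$ is bounded by $K^{C_0}$, apart from a function of $L^2$ norm $O(K^{-2}\|b\|_2)$ and a negligible error. Since $K^{-1/2}=\tau^{3/2}$, the lemma follows from Plancherel's theorem.
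\end{proof}

For $h=be^{iP}$ and $1/2\leqslant\lambda\leqslant2$, put
\[
H_\lambda(x)=(2\pi)^{-3/2}\int_{\R^3}b(\xi)e^{i\lambda(P(\xi)-x\cdot\xi)}\,d\xi,
\]
so that $H_1=\hat h$.

\begin{lemma}\label{lem:spread}
If $h$ has type $(B,\delta)$ on $\R^3$ and $\tau=R^{-\e}$, then
\[
\bigl\|(|H_\lambda|-\tau^{-C_0}B\delta)_+\bigr\|_2\leqslant\tau B|\Omega|^{1/2}+R^{-A}
\]
uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:hessian} with $\tau^3$ in place of $\tau$, and estimate the exceptional part by Plancherel's theorem. On each remaining set apply Lemma~\ref{lem:generic}, with $\tau^2$ in place of $\tau$, to the wave $(\tau^{-C_0}B\delta)^{-1}be^{i\lambda P}$.
\end{proof}

The following lemma is the main step. It writes $\hat h$ as a sum of few waves, and controls each summand separately in terms of $h$.

\begin{lemma}\label{lem:transform}
Let $h=be^{iP}$ be a wave on $\R^3$. There are at most $R^\eta$ waves $h_j=b_je^{iP_j}$, moderate numbers $B_j\lesssim\|b\|_1$, and positive measures $\nu_j$ on $[1/2,2]$ of mass at most $R^\eta$, with the following properties.
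\begin{enumerate}
\item[(a)] $\|\hat h-\sum_jh_j\|_2\leqslant R^{-A}$.
\item[(b)] On $\Omega_j=\{b_j\ne0\}$ we have $B_j/2\leqslant|b_j|\leqslant B_j$, and almost everywhere on $\Omega_j$
\[
B_j\leqslant\int|H_\lambda|\,d\nu_j(\lambda).
\]
\item[(c)] For every flat box $\Theta^*$ of $h_j$ there are a box $\Theta$ and an affine $L$ with
\[
|\Theta||\Theta^*|\leqslant R^\eta,\qquad B_j\leqslant R^\eta\int_{\Theta\cap\{|P-L|\leqslant1\}}|b|\,d\xi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a small power of $R$. It suffices to prove the lemma with $O(K^{C_0})$ in place of $R^\eta$. We omit factors of $2\pi$.

On each coordinate line $h$ has variation at most $R^C$. Hence $\|h(\cdot+v)-h\|_2^2\leqslant R^C|v|$, and the $L^2$ norm of $\hat h$ outside a large cube of side $R^C$ is smaller than $R^{-2A}$. We work in this cube.

\smallskip
{\bf Step 1.} Put
\[
f_x(\xi)=P(\xi)-x\cdot\xi,\qquad F(s,x)=\int_{\{f_x\leqslant s\}}b\,d\xi.
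\]
Then $\hat h(x)=\int e^{is}\,d_sF(s,x)$. Choose a moderate $s_0$ larger than all values of $|f_x|$ on $\Omega$. By Lemma~\ref{lem:integral}, on $|s|\leqslant s_0$ the function $F$ is a sum of $N\lesssim K^{C_0}$ definable functions $F_i$ bounded by $R^C$, up to an error which is negligible in $L^1(ds\,dx)$.

For each $x$, collect the breakpoints in $s$ of all the $F_i$, together with $\pm s_0$. Group them into clusters by cutting at all gaps longer than $10K$. A cluster begins at some breakpoint $c(x)$, and has length in $(l-1,l]$ for an integer $0\leqslant l\lesssim NK$. Fix smooth functions $0\leqslant\chi_l\leqslant1$ with
\[
\chi_l=1\ \text{on }[-K,l+K],\qquad \operatorname{supp}\chi_l\subset[-2K,l+2K],\qquad |\chi_l^{(k)}|\lesssim K^{-k}.
\]
Let $\chi(s,x)$ be the sum of $\chi_l(s-c(x))$ over the clusters.

For $|s|\leqslant s_0$, we have $|\p_s^kF_i|\lesssim R^CK^{-k}$ on the support of $1-\chi$. Integrate by parts once in $\int e^{is}(1-\chi)\,d_sF$, replace $F$ by $\sum F_i$, and integrate by parts repeatedly. This shows that the integral is negligible in $L^1(dx)$. It is bounded by $\|b\|_1$, so it is negligible in $L^2(dx)$ too.

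By (CD), the combinatorial description of the clusters is constant on each of $O(K^{C_0})$ definable sets. Thus, up to a negligible error, $\hat h$ is a sum of $O(K^{C_0})$ functions $1_X(x)e^{ic(x)}\beta(x)$, where $X$ and $c$ are definable and
\begin{equation}\label{beta}
\beta(x)=\int b(\xi)\,g\bigl(f_x(\xi)-c(x)\bigr)\,d\xi,\qquad g(s)=e^{is}\chi_l(s).
\end{equation}

\smallskip
{\bf Step 2.} The function $g$ is negligibly close to a piecewise polynomial of bounded degree with $O(NK^2)$ pieces. By Lemma~\ref{lem:integral}, outside a set of negligible measure, $\beta$ is negligibly close to a definable function on each of $O(K^{C_0})$ disjoint definable sets. Split these functions dyadically according to their modulus, and discard the parts of modulus less than $R^{-A'}$. Here $A'$ is chosen so large that (a) holds, and all the approximations are made much more accurate than $R^{-A'}$. This defines $b_j$ and $B_j$, and we put $P_j=c$. Note that $B_j\lesssim\|b\|_1$, since $|\beta|\leqslant\|b\|_1$.

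We have $\|\hat g\|_1\lesssim N$, and the integral of $|\hat g|$ outside $[1/2,2]$ is negligible. Fourier inversion in \eqref{beta} gives
\[
|\beta(x)|\lesssim\int_{1/2}^2|H_\lambda(x)|\,|\hat g(\lambda)|\,d\lambda
\]
up to a negligible error. This proves (b).

\smallskip
{\bf Step 3.} Let $\Theta^*=x_0+T[-1,1]^3$ be flat for $h_j$, so that
\[
c(x_0+Tv)=c_0-\xi_0\cdot Tv-r(v),\qquad |r|\leqslant1\ \text{on }[-1,1]^3.
\]
By Lemma~\ref{lem:regular}(i), this cube contains a ball of radius $\gtrsim1$ on which $r$ has bounded derivatives of each fixed order, and on which the real and imaginary parts of $b_j(x_0+Tv)$ do not change sign. For a non-negative bump function $\varphi$ on this ball,
\[
B_j\lesssim\Bigl|\int\beta(x_0+Tv)\varphi(v)\,dv\Bigr|\leqslant\int|b(\xi)|\,|J(\xi)|\,d\xi,
\]
where, with $\zeta={}^tT(\xi-\xi_0)$,
\[
J(\xi)=\int g\bigl(f_{x_0}(\xi)-c_0-\zeta\cdot v+r(v)\bigr)\varphi(v)\,dv.
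\]
After the factor $e^{-i\zeta\cdot v}$ is removed, the derivatives of order $k$ of the integrand are $O((1+|\zeta|/K)^k)$. Hence $J=O(K^{-k})$ for every $k$ when $|\zeta|\geqslant K$, and this region contributes negligibly.

What remains is contained in the box $\Theta=\{\xi:\max_i|\zeta_i|\leqslant K\}$, which satisfies $|\Theta||\Theta^*|\lesssim K^3$. On $\Theta$ the function $J$ is bounded, and it vanishes unless $|f_{x_0}(\xi)-c_0|\lesssim NK$. This set is covered by $O(NK)$ sets of the form $\{|P-L|\leqslant1\}$, and (c) follows.
\end{proof}

\section{Decay estimates}

For $\rho>0$ define
\[
[h]_\rho=\inf\bigl\{\rho^{-1}\|u\|_\infty+\rho\|\hat v\|_\infty+\|e\|_2\ :\ h=u+v+e\bigr\}.
\]
This quantity is subadditive and homogeneous, and $[h]_\rho=[\hat h]_{1/\rho}$.

\begin{lemma}\label{lem:iterate}
If $h$ has type $(B,\delta)$ on $\R^3$, then $\sup_\rho[h]_\rho\lesssim R^\e B\delta^{1/2}$.
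\end{lemma}

\begin{proof}
Dividing by a constant, assume $B^2\delta=1$. Put $\tau=R^{-\e}$, and let $\Lambda=\tau^{-C_0}$ be the factor in Lemma~\ref{lem:spread}. We prove the following statement by induction on the integer $J\geqslant0$. For every $\eta>0$, every $\rho>0$ and all such waves,
\begin{equation}\label{induct}
B|\Omega|^{1/2}\leqslant\tau^{-J}\quad\Longrightarrow\quad[h]_\rho\lesssim R^\eta\Lambda.
\end{equation}
The implied constant may depend on $J$, on $\eta$ and on the bounds defining the wave. Since $B|\Omega|^{1/2}\leqslant R^C$, a bounded value of $J$ suffices. Since $C_0$ is absolute and $\e,\eta$ are arbitrary, \eqref{induct} implies the lemma.

If $J=0$, then $[h]_\rho\leqslant\|h\|_2\leqslant1$. If $B\leqslant\rho$, then $[h]_\rho\leqslant1$. So let $J\geqslant1$ and $B>\rho$. Then $B\delta<1/\rho$. Apply Lemma~\ref{lem:transform}, and consider one of the waves $h_j$.

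We first determine its type. Let $\Theta^*$ be flat for $h_j$, with $|\Theta^*|\geqslant B_j^{-2}$. Take $\Theta$ and $L$ from (c), and put $Z=\Theta\cap\Omega\cap\{|P-L|\leqslant1\}$. Then $B_j\leqslant R^\eta B|Z|$, and both $|Z|$ and $|\Theta|$ are moderate. Every box in $Z$ is flat for $h$, so Lemma~\ref{lem:inner} gives $|Z|^2\lesssim\delta|\Theta|\log^6R$. Consequently
\[
B_j^2|\Theta^*|\lesssim R^{2\eta}B^2\delta\,|\Theta||\Theta^*|\log^6R\leqslant R^{3\eta}\log^6R.
\]
Thus $h_j$ has type $(B_j,R^{4\eta}B_j^{-2})$. In other words, $R^{-2\eta}h_j$ has a type normalized in the same way as that of $h$.

If $B_j\leqslant2R^\eta\Lambda/\rho$, then $[h_j]_{1/\rho}\leqslant2R^\eta\Lambda$. Otherwise (b) gives
\[
B_j\leqslant2\int\bigl(|H_\lambda|-\Lambda/\rho\bigr)_+\,d\nu_j(\lambda)\qquad\text{a.e. on }\Omega_j.
\]
Lemma~\ref{lem:spread} and Minkowski's inequality now yield
\[
B_j|\Omega_j|^{1/2}\leqslant2R^\eta\bigl(\tau^{1-J}+R^{-A}\bigr)\leqslant R^{2\eta}\tau^{1-J}.
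\]
The induction hypothesis applies to $R^{-2\eta}h_j$, and gives $[h_j]_{1/\rho}\lesssim R^{3\eta}\Lambda$.

Summing over $j$ and using (a), we obtain $[h]_\rho=[\hat h]_{1/\rho}\lesssim R^{4\eta}\Lambda$. Since $\eta$ is arbitrary, \eqref{induct} follows.
\end{proof}

\begin{lemma}\label{lem:multiplier}
Let $h=be^{iP}$ be a wave on $\R^3$, and let $M$ be moderate. Assume one of the following.
\begin{enumerate}
\item[(i)] $\theta\leqslant1/2$, and $|\Theta|^\theta\inf_\Theta|b|\leqslant M$ for every flat box $\Theta$.
\item[(ii)] $\int_{\Theta\cap\{|P-L|\leqslant1\}}|b|\leqslant M|\Theta|^{1-\theta}$ for all $\Theta$ and $L$.
\end{enumerate}
Then $\|h(D)\|_{q'\to q}\lesssim R^\e M$.
\end{lemma}

\begin{proof}
For $0\leqslant\vartheta\leqslant1$ let $N_\vartheta(h)$ be the best constant in
\[
|(h(D)f,g)|\leqslant N_\vartheta(h)\,(|E||F|)^{(1+\vartheta)/2},\qquad |f|\leqslant1_E,\quad|g|\leqslant1_F.
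\]
It is log-convex in $\vartheta$, and
\[
N_0(h)\leqslant\|h\|_\infty,\qquad N_1(h)\leqslant\|\hat h\|_\infty,\qquad N_{1/2}(h)\leqslant\|h\|_2.
\]
The last bound is the geometric mean of the bounds $\|h\|_2|E||F|^{1/2}$ and $\|h\|_2|E|^{1/2}|F|$. Choosing $\rho=(|E||F|)^{1/4}$, we see that $N_{1/2}(h)\leqslant\sup_\rho[h]_\rho$. By Lemma~\ref{lem:iterate}, a wave $h$ of type $(B,\delta)$ therefore satisfies
\begin{equation}\label{half}
N_{1/2}(h),\ N_{1/2}(\mathcal F^{-1}h)\lesssim R^\e B\delta^{1/2}.
\end{equation}

It suffices to prove $N_\theta(h)\lesssim R^\e M$. Indeed, the $L^2\to L^2$ and $L^1\to L^\infty$ norms of $h(D)$ are at most $R^C$. Marcinkiewicz interpolation then gives strong bounds $O(R^{2\e}M)$ at exponents close to $\theta$ on either side, and the Riesz--Thorin theorem gives one at $\theta$.

Assume (i). The part of $h$ where $|b|\leqslant R^{-A}$ is negligible. Split the rest into $O(\log R)$ waves on which $B/2\leqslant|b|\leqslant B$. Each has type $(B,\delta)$ with $B\delta^\theta=2M$. For such a wave, \eqref{half} gives
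\[
N_\theta\leqslant N_0^{1-2\theta}N_{1/2}^{2\theta}\lesssim R^\e B\delta^\theta=2R^\e M.
\]

Assume (ii). If $\theta\leqslant1/2$, then (i) holds. If $\theta>1/2$, apply Lemma~\ref{lem:transform}. By (c), $h_j$ has type $(B_j,\delta_j)$ with $B_j\delta_j^{1-\theta}=R^{2\eta}M$. By \eqref{half},
\[
N_\theta(\mathcal F^{-1}h_j)\leqslant N_{1/2}^{2-2\theta}N_1^{2\theta-1}\lesssim R^\e B_j\delta_j^{1-\theta}=R^{\e+2\eta}M.
\]
The error in (a) has $L^2$ norm at most $R^{-A}$, and $L^\infty$ norm $O(R^\eta\|b\|_1)$. By the same interpolation its contribution is negligible. Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:decay}}]
Assume $w\not\equiv0$, and put $R=\langle t\rangle$. A cube of side $c/R$ shows that $M(t)\gtrsim R^{-3}$, and clearly $M(t)\lesssim1$. Both parts are thus trivial for bounded $t$, and we let $R$ be large.

Cover the support of $w=\chi|W|^\gamma$ by $O(R^{3\e})$ disjoint cubes of side $R^{-\e}$. On each cube replace $\chi$, $W$ and $P$ by Taylor polynomials, with errors negligible in $C^2$. On a bounded interval, $|s|^\gamma$ is negligibly close to a piecewise polynomial of bounded degree with $O(R^\e\log R)$ pieces. Hence $we^{itP}$ is a sum of $O(R^{5\e})$ waves $be^{it\tilde P}$, plus a uniformly negligible function with bounded support. Here $\tilde P$ is a polynomial of bounded degree.

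We discard the points where $|b|<R^{-A}$, and make the approximations accurate enough in terms of $A$. Then on the support of each wave,
\[
R^{-A}\leqslant|b|\leqslant2w,\qquad |t\tilde P-tP|\leqslant1.
\]
So each wave satisfies Lemma~\ref{lem:multiplier}(ii) with $M\lesssim M(t)$. This proves Part I.

In Part II we may also arrange that $|b|\lesssim|\det\tilde P''|^\beta$, because $|\det P''|\geqslant R^{-C}$ on the support of $b$. Let $\Theta$ be a flat box. The polynomial $t\tilde P-L$ is bounded by one on $\Theta$. Rescaling $\Theta$ to a cube gives $|\det(t\tilde P)''|\lesssim|\Theta|^{-2}$ on $\Theta$. Since $|\Theta|\lesssim1$ and $\theta\geqslant2\beta$,
\[
|\Theta|^\theta|b|\lesssim|t|^{-3\beta}|\Theta|^{\theta-2\beta}\lesssim|t|^{-3\beta}\quad\text{on }\Theta.
\]
Now apply Lemma~\ref{lem:multiplier}(i).
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:strichartz}}]
By dyadic decomposition it suffices to prove a bound $O(R^\e\|\phi\|_2)$ when $\hat\phi$ is supported in $|\xi|\leqslant R$. The part where $|\det P''|\leqslant R^{-A}$ is handled by Bernstein's inequality. The rest splits into $O(\log R)$ definable sets $\Omega$, on each of which $|\det P''|$ is comparable to a constant $d$.

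As above, the flat boxes of $1_\Omega e^{itP}$ have volume $O((|t|^3d)^{-1/2})$. Lemma~\ref{lem:multiplier}(i) gives
\[
\|d^{\theta/2}1_\Omega(D)e^{itP(D)}\|_{q'\to q}\lesssim R^\e|t|^{-3\theta/2}
\]
for $R^{-A}\leqslant|t|\leqslant1$. For smaller $|t|$ the same bound follows from Bernstein's inequality. Since $3\theta/2=2/r<1$, the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality finish the proof.
\end{proof}

\section{Resolvent estimates}

As in \cite{chihara}, we obtain the resolvent bound from a trace estimate and its H\"older continuity in the spectral parameter. Let $\Sigma$, $w$ and $q$ be as in Theorem~\ref{thm:resolvent}. On $\Sigma$ put
\[
d\mu(\omega)=\frac{|\omega|^{m-4\theta}w(\omega)}{|\nabla a(\omega)|}\,d\sigma(\omega),
\qquad
F(s)=\int_\Sigma\hat f(s\omega)\overline{\hat g(s\omega)}\,d\mu(\omega).
\]
The extra factor is smooth and positive, so Theorem~\ref{thm:restriction} applies to $\mu$.

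\begin{lemma}\label{lem:holder}
There is $c>0$ such that, for $s,s'\in[1/2,2]$,
\[
|F(s)|\leqslant C\|f\|_{q'}\|g\|_{q'},\qquad |F(s)-F(s')|\leqslant C|s-s'|^c\|f\|_{q'}\|g\|_{q'}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{restr}. It also holds for some $q_1<q$, since the range of $q$ is open.

Next, $|\hat\mu(x)|\leqslant C\langle x\rangle^{-c}$ for some $c>0$. To see this, consider a piece of $\mu$ on a graph, with its weight $w_0$ on $\R^3$. Test \eqref{young} on translates of a Schwartz function whose transform equals one on the support of $w_0$. This bounds the transform of the piece at $(x',t)$ by $C\langle t\rangle^{-\kappa}$. The H\"older continuity of $w_0e^{itP}$ also gives the bound $C(\langle t\rangle/|x'|)^{c}$, which we use when $|x'|\geqslant\langle t\rangle^2$.

Since $\hat\mu$ is Lipschitz,
\[
|\hat\mu(sx)-\hat\mu(s'x)|\leqslant C\min\bigl(|s-s'||x|,\langle x\rangle^{-c}\bigr)\leqslant C|s-s'|^{c'}
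\]
for some $c'>0$. Therefore $|F(s)-F(s')|\leqslant C|s-s'|^{c'}\|f\|_1\|g\|_1$. Interpolation with the bound at $q_1$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:resolvent}}]
The norm in \eqref{resolvent} is invariant under dilations, so we may assume $|\zeta|=1$. Where $a(\xi)\notin[1/2,2]$, the symbol is $O(|\xi|^{-4\theta})$. This part is bounded by the Cauchy--Schwarz inequality and the Sobolev inequality $\||D|^{-2\theta}f\|_2\leqslant C\|f\|_{q'}$.

In the coordinates $\xi=s\omega$, the remaining part of the sesquilinear form is
\[
\int_{1/2}^2\frac{s^{m-1}\,G(s)}{\zeta-s^m}\,ds,\qquad G(s)=s^{4-4\theta}F(s).
\]
We have $|\zeta-s^m|\geqslant c|s-1|$. By Lemma~\ref{lem:holder}, replacing $G(s)$ by $G(1)$ costs $O(\|f\|_{q'}\|g\|_{q'})$. The integral of $s^{m-1}/(\zeta-s^m)$ over $[1/2,2]$ is bounded uniformly for $|\zeta|=1$, $\zeta\ne1$. This proves \eqref{resolvent}.

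Conversely, assume \eqref{resolvent} for some weight and some $q$. Take $g=f$ with $\hat f\in C_0^\infty(\R^4)$, put $\zeta=1+i\eta$, and let $\eta\downarrow0$. The imaginary part of the form tends to a non-zero constant multiple of $F(1)$. This gives \eqref{restr}, and Knapp's example gives \eqref{knapp} with $\alpha=2/q$.
\end{proof}

\end{document}
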